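# THE CHEMICAL DISTANCE IN LONG-RANGE PERCOLATION WITHOUT INDEPENDENCE

Claude

*Autonomous unpublished manuscript*

We study random graphs on $\mathbb Z^d$ in which, conditionally on all other bonds, sites $x$ and $y$ are joined with probability $|x-y|^{-s+o(1)}$, where $s\in(d,2d)$. No independence, mixing or correlation inequality is assumed, and short bonds are arbitrary. For every translation-invariant law of this kind, we prove that the graph distance on the infinite component is $(\log|x-y|)^{\Delta+o(1)}$, where $\Delta^{-1}=\log_2(2d/s)$. If the law is ergodic and the $o(1)$ in the hypothesis passes an integral test, then, in probability,

$$D(x,y)=(1+o(1))\,\phi(|x-y|)\,(\log|x-y|)^{\Delta}$$

for a deterministic, continuous, log-log-periodic function $\phi$. The integral test cannot be weakened. The results apply to the free and wired long-range random-cluster measures whenever they percolate. We also obtain the exponent $\Delta$ without translation invariance.

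## 1. Introduction.

### 1.1. *Motivation.*

Suppose that sites $x,y\in\mathbb Z^d$ are joined independently, in a translation-invariant way, with probability $|x-y|^{-s+o(1)}$, where $d<s<2d$. Biskup [4, Theorem 1.1] showed that if an infinite component exists, the graph (or chemical) distance on it is $(\log|x-y|)^{\Delta+o(1)}$. Here and below,

$$\gamma=\frac{s}{2d}\qquad\text{and}\qquad \Delta=\frac{\log 2}{\log(1/\gamma)}.\tag{1.1}$$

Many long-range models, notably the graphical representations of the Ising and Potts models, have dependent bonds. Often all that is known throughout the percolative phase is ergodicity and a bound on the conditional probability of a single bond. This is enough for uniqueness of the infinite component [8, 11]. We show that it also determines the exponent of the chemical distance and, under an optimal integral condition, gives a law of large numbers for it.

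Section 1.2 states the results, and Sections 1.3 and 1.4 give their context. Section 2 describes the method. Section 3 shows that large components are dense in finite boxes, and Section 4 contains the proofs of the main theorems.

### 1.2. *The model and main results.*

Let $|\cdot|$ be the $\ell^\infty$-norm. A *bond* is an unordered pair $e=\{x,y\}$ of distinct sites of $\mathbb Z^d$, and its length is $|e|=|x-y|$. Let $\omega=(\omega_e)$ be a random $\{0,1\}$-valued configuration with law $\mathbb P$, and call $e$ *occupied* if $\omega_e=1$. We write $D(x,y)$ for the distance in the graph of occupied bonds and $\mathscr C_\infty$ for the set of sites in infinite components. Put

$$\hat p_e=\mathbb P(\omega_e=1\mid \omega_f,\ f\ne e).$$

Fix $d\ge1$, $s\in(d,2d)$, an integer $r_0\ge2$ and a nonincreasing function $\epsilon\colon[2,\infty)\to[0,\infty)$ that tends to zero. Our hypotheses are that, almost surely, for all bonds with $|e|\ge r_0$,

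$$\hat p_e\ge |e|^{-s-\epsilon(|e|)},\tag{LB}$$

$$\hat p_e\le |e|^{-s+\epsilon(|e|)}.\tag{UB}$$

For independent, translation-invariant bonds this is the decay assumption of [4].

**Theorem 1.1.** *Let $\mathbb P$ be translation invariant, satisfy* (LB) *and* (UB)*, and have $\mathbb P(0\in\mathscr C_\infty)>0$. Then for all $\zeta>0$,*

$$\lim_{|x|\to\infty}\mathbb P\Big(\Big|\frac{\log D(0,x)}{\log\log|x|}-\Delta\Big|\le\zeta\ \Big|\ 0,x\in\mathscr C_\infty\Big)=1.\tag{1.2}$$

*The upper bound on $D(0,x)$ requires only* (LB).

The sharp asymptotic involves the condition

$$\int_2^\infty\frac{\epsilon(r)}{r\log r}\,dr<\infty.\tag{1.3}$$

It holds for $\epsilon(r)=C/\log r$, that is, whenever $\hat p_e$ is within constant factors of $|e|^{-s}$. In particular, the choice of norm is immaterial.

**Theorem 1.2.** *In the setting of Theorem 1.1, suppose that $\mathbb P$ is ergodic and that* (1.3) *holds. Then there is a continuous function $\phi\colon(1,\infty)\to(0,\infty)$ with $\phi(r^\gamma)=\phi(r)$ such that, for all $\zeta>0$,*

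$$\lim_{|x|\to\infty}\mathbb P\Big(\Big|\frac{D(0,x)}{\phi(|x|)(\log|x|)^\Delta}-1\Big|\le\zeta\ \Big|\ 0,x\in\mathscr C_\infty\Big)=1.\tag{1.4}$$

Condition (1.3) is exactly what is needed. Without it, $D(0,x)$ need not even have a deterministic order of magnitude.

**Theorem 1.3.** *For every $\epsilon$ violating* (1.3) *there is a translation-invariant, mixing law $\mathbb P$, satisfying* (LB) *and* (UB) *and with $\mathscr C_\infty=\mathbb Z^d$, such that*

$$\liminf_{i\to\infty}\mathbb P\big(D(0,x_i)\le m_i\big)\ge\tfrac13\quad\text{and}\quad\liminf_{i\to\infty}\mathbb P\big(D(0,x_i)\ge i\,m_i\big)\ge\tfrac13$$

*for some sites $x_i$ with $|x_i|\to\infty$ and some numbers $m_i>0$.*

Finally, we drop translation invariance. Let $\mathcal E_\zeta(x,y)$ be the event that $x,y\in\mathscr C_\infty$ but $D(x,y)$ does not lie between $(\log|x-y|)^{\Delta-\zeta}$ and $(\log|x-y|)^{\Delta+\zeta}$. A *box of side $L$* is a translate of $\{1,\dots,L\}^d$.

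**Theorem 1.4.** *Let $\mathbb P$ be any law satisfying* (LB) *and* (UB)*, and let $\zeta\in(0,1)$.*

(a) *As $N\to\infty$, uniformly over boxes $\Lambda$ of side $N$,*
$$N^{-2d}\sum_{x,y\in\Lambda,\ x\ne y}\mathbb P(\mathcal E_\zeta(x,y))\to0.$$

(b) *If the bonds are independent and $\inf_x\mathbb P(x\in\mathscr C_\infty)>0$, then $\mathbb P(\mathcal E_\zeta(x,y))\to0$ uniformly as $|x-y|\to\infty$.*

### 1.3. *Discussion.*

The refinements of [4] closest to this paper concern independent bonds with all nearest neighbors joined. Biskup [5] showed that the exponent $\Delta$ also governs the diameter of a box. Biskup and Lin [7] proved $D(0,x)\asymp(\log|x|)^\Delta$ for pure power decay and obtained an asymptotic like (1.4) in a continuum model. Biskup and Krieger [6] transferred it to $\mathbb Z^d$, for probabilities asymptotic to $\beta|e|^{-s}$, for all but countably many $\beta$ and for most $x$ in a large ball.

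Theorem 1.2 gives this asymptotic for every $\beta$, for every distant $x$, and on a general infinite component, as proposed in [6, Section 2.2]. Its main point, however, is that independence plays no role. Theorem 1.4 confirms the expectation in [4, Remark 1.1] that translation invariance can be dispensed with. We do not decide when $\phi$ is constant; it is nonconstant for large $\beta$ in the model of [6].

For dependent models, the linear regime of the chemical distance was studied by Drewitz, Ráth and Sapozhnikov [9] and by Lüchtrath [14]. Both works assume a quantitative decay of correlations. No such rate is available here.

The upper bound in [4] rests on Berger's theorem [3] that percolation forces large components in finite boxes. Moreno Alonso and Komjáthy [15] have recently developed that theory, again for independent bonds, on graphs of polynomial growth. Berger's proof merges components by splitting the configuration into two independent parts. Related bounds on the coexistence of two large components use independence [13] or the strong FKG property [10]. Our substitute, Lemma 3.4, needs only a lower bound on $\hat p_e$.

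### 1.4. *Relation to the random-cluster model.*

Consider the random-cluster model with cluster weight $q>0$ and bond parameters $p_e=1-\exp(-\beta J_e)$, where $J$ is translation invariant and $J_e\asymp|e|^{-s}$. In finite volume, the conditional probability that $e$ is occupied is either $p_e$ or $p_e/(p_e+q(1-p_e))$. The resulting bounds survive weak limits and mixtures. So all infinite-volume limits satisfy (LB), (UB) and (1.3).

For $q\ge1$, the free and wired limits are translation invariant and ergodic by the standard monotonicity argument (see [1] and [12, Chapter 4]). Thus (1.4) holds for each of them at every $\beta$ at which it percolates. For $q<1$, where the FKG inequality fails, (1.2) holds for every percolating translation-invariant limit. By contrast, comparison with independent bonds gives no upper bound unless the dominated independent model itself percolates.

## 2. Main ideas of the proof.

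We first fix some conventions. Increasing $r_0$, we assume $2\epsilon(r_0)<\min\{s-d,2d-s\}$. We write

$$\Lambda_R(x)=\{y:|y-x|\le R\},\qquad A(x;n,R)=\{y\in\Lambda_R(x):D(x,y)\le n\}.$$

Suppose that $\hat p_e\ge p$ and that making $e$ occupied maps an event $F$ into an event $F'$. Conditioning on the other bonds gives

$$\mathbb P(F')\ge p\,\mathbb P(F).\tag{2.1}$$

Let $\overline{\mathbb P}$ be the law of independent bonds with probabilities $\bar p_e=1$ for $|e|<r_0$ and $\bar p_e=|e|^{-s+\epsilon(|e|)}$ otherwise. Its graph is locally finite. Under (UB), revealing the bonds one at a time shows that $\overline{\mathbb P}$ stochastically dominates $\mathbb P$.

Since $\epsilon$ is monotone, for any $\lambda>1$ and $R\ge2$ condition (1.3) is equivalent to

$$\sum_{j\ge0}\epsilon(R^{\lambda^j})<\infty,\tag{2.2}$$

and the sum then tends to zero as $R\to\infty$.

### 2.1. *Upper bound.*

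We use the binary structure of paths found in [4]. If two sites each reach about $R^d$ nearby sites in $n$ steps, and they are about $R^{1/\gamma}$ apart, then one further bond joins them in $2n+1$ steps.

Without mixing, we cannot ask that every box contain such sites. Instead we follow a set of good sites upward through the scales. A good site survives unless it has few good sites around it or is unlucky with its bonds. Both losses have small density, however the good sites are arranged. The initial set of good sites comes from Section 3.

### 2.2. *Lower bound.*

A lower bound of the right order follows from domination by $\overline{\mathbb P}$. For (1.4) we work along doubly exponential scales, as in [7], and consider the least $n$ for which $\mathbb E|A(0;n,R)|\ge R^{d-\kappa}$.

One favorable scale produces a positive density of sites that are good at all larger scales. By ergodicity and uniqueness, every site of $\mathscr C_\infty$ is at finite distance from one of them. Hence a limit inferior over scales bounds the distance from above at every large scale. Conversely, a short path to a single site $x$ can be cut at its longest bond, and translates of the two halves can be rejoined into short paths to many sites. This gives the matching lower bound for each $x$.

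## 3. Percolation in finite boxes.

### 3.1. *Size of the connected components.*

Throughout this section we assume (LB). Let $\mathscr C_\Lambda(x)$ be the component of $x$ in the graph restricted to $\Lambda$. The next theorem says that few sites lie in components of intermediate size.

**Theorem 3.1.** *For all $\kappa,\zeta>0$ there is $K<\infty$ such that, for arbitrarily large $L$, every box $\Lambda$ of side $L$ satisfies*

$$\mathbb E\big|\{x\in\Lambda:K\le|\mathscr C_\Lambda(x)|<L^{d-\kappa}\}\big|\le\zeta|\Lambda|.$$

**Corollary 3.2.** *Suppose that $\mathbb P$ is translation invariant or satisfies* (UB)*. For all $\kappa,\zeta>0$ there are arbitrarily large $L$ such that every box $\Lambda$ of side $L$ satisfies*

$$\mathbb E\big|\{x\in\Lambda\cap\mathscr C_\infty:|\mathscr C_\Lambda(x)|<L^{d-\kappa}\}\big|\le\zeta|\Lambda|.$$

### 3.2. *Outline of the proof.*

Like Berger [3], we pass through a sequence of scales while letting the required density decrease. The first lemma starts this process. It is a finite-volume form of the Burton–Keane argument [8].

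**Lemma 3.3.** *Let a box $\Lambda$ be tiled by boxes of side $L$, and let $Q(x)$ be the tile containing $x$. If $\delta L^d\ge(2r_0+1)^d$, then the set*

$$Z=\{x\in\Lambda:|\mathscr C_\Lambda(x)|\ge K,\ |\mathscr C_\Lambda(x)\cap Q(x)|<\delta L^d\}$$

*satisfies $\mathbb E|Z|\le(4\delta+L^{10d}/K)|\Lambda|$.*

The second lemma gives the step from one scale to the next.

**Lemma 3.4.** *Let $Q,Q'$ be disjoint subsets of a box $\Lambda$, and suppose that $\hat p_e\ge p>0$ for all bonds between $Q$ and $Q'$. Put $h(B)=|B\cap Q|-|B\cap Q'|$. Then for all $x,y\in\Lambda$ and $a>0$,*

$$\mathbb P\big(h(\mathscr C_\Lambda(x))\ge a,\ h(\mathscr C_\Lambda(y))\le-a\big)\le\frac1{pa^2}.\tag{3.1}$$

To prove (3.1) we insert a bond between the two components. The new configuration may have many pivotal bonds, so we must be able to tell which one was inserted. The function $h$ will identify it.

### 3.3. *Preparations.*

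*Proof of Lemma 3.3.* All connections are within $\Lambda$. Call a site $o$ a *trifurcation* if it has three occupied bonds, the removal of any one of which disconnects at least $K$ sites from $o$.

There are at most $|\Lambda|/K$ trifurcations. To see this, take a rooted spanning tree of each component. Every trifurcation has two children whose subtrees contain at least $K$ sites each. By induction from the leaves, a subtree with at least $K$ sites and $m$ trifurcations has at least $(m+1)K$ sites.

Fix a tile $Q$ and a site $o\in Q$. Each component meets $Z\cap Q$ in fewer than $\delta L^d$ sites. If $|Z\cap Q|>4\delta L^d$, we can therefore choose $z_1,z_2,z_3\in Z\cap Q$ outside $\Lambda_{r_0}(o)$ so that $o,z_1,z_2,z_3$ lie in four different components. Occupying the three bonds $\{o,z_i\}$ makes $o$ a trifurcation. There are at most $L^{3d}$ triples, and each of these bonds has $\hat p_e\ge L^{-2d}$. By (2.1),

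$$\mathbb P(|Z\cap Q|>4\delta L^d)\le L^{9d}\,\mathbb P(o\text{ is a trifurcation}).$$

The expected number of such tiles is thus at most $L^{9d}|\Lambda|/K$, and the claim follows. $\square$

*Proof of Lemma 3.4.* Again all connections are within $\Lambda$. Let $F$ be the event in (3.1). On $F$, the components $C=\mathscr C_\Lambda(x)$ and $C'=\mathscr C_\Lambda(y)$ are distinct.

A *branch* of $C$ is a nonempty set consisting of all the sites that the removal of one given bond disconnects from $x$. Branches are subtrees of any spanning tree rooted at $x$, so any two are nested or disjoint. Let $U$ be the union of the branches $B$ with $h(B)\le0$. It is the disjoint union of the maximal such branches, so $h(U)\le0$. (This is the selection argument familiar from maximal inequalities.) Consequently,

$$|(C\setminus U)\cap Q|\ge h(C\setminus U)\ge a.$$

Thus there are at least $a$ sites $u\in C\cap Q$ such that $h(B)>0$ for every branch $B$ containing $u$. In the same way, defining branches of $C'$ relative to $y$, there are at least $a$ sites $v\in C'\cap Q'$ such that $h(B')<0$ for every branch $B'$ containing $v$. Call the resulting bonds $e=\{u,v\}$ *admissible*.

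Whenever $x$ and $y$ are connected, give each bond whose removal separates them a *score*: the value of $h$ on the component of $x$ after that removal. Let $M_e$ be the event that $e$ is such a bond and has a strictly larger score than all others. The events $M_e$ are disjoint.

Take a configuration in $F$ and occupy an admissible bond $e=\{u,v\}$. Its score is $h(C)$. Removing any other separating bond leaves $x$ with one of two kinds of component:

- $C\setminus B$, where $B$ is a branch of $C$ containing $u$;
- $C\cup B'$, where $B'$ is a branch of $C'$ containing $v$.

In both cases the score is smaller than $h(C)$, so $M_e$ occurs. By (2.1),

$$1\ge\sum_e\mathbb P(M_e)\ge p\sum_e\mathbb P(F,\ e\text{ is admissible})\ge pa^2\,\mathbb P(F).\qquad\square$$

### 3.4. *Proofs of Theorem 3.1 and Corollary 3.2.*

*Proof of Theorem 3.1.* Put $s'=s+\epsilon(r_0)<2d$. Decreasing $\kappa$ strengthens the claim, so assume $2\kappa<2d-s'$. Let $L_i=2^{i^2}$ and let $\Lambda$ have side $L_m$. For each $i\le m$, tile $\Lambda$ by boxes of side $L_i$, called $i$-blocks, and let $Q_i(x)$ be the one containing $x$. Call $x$ *$i$-dense* if

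$$|\mathscr C_\Lambda(x)\cap Q_i(x)|\ge L_i^{d-\kappa}.$$

Suppose $L_i\ge r_0$. Fix an $(i+1)$-block $\hat Q$, and let $Y$ be the set of its sites that are $i$-dense but not $(i+1)$-dense. Put $a=\frac12L_i^{d-\kappa}$. We sort the pairs $(x,y)\in Y^2$ into three classes.

1. The blocks $Q_i(x)$ and $Q_i(y)$ coincide or touch. There are at most $(3L_i)^d|\hat Q|$ such pairs.
2. One of $|\mathscr C_\Lambda(x)\cap Q_i(y)|$ and $|\mathscr C_\Lambda(y)\cap Q_i(x)|$ exceeds $a$. The component of a site in $Y$ has more than $a$ sites in at most $L_{i+1}^{d-\kappa}/a$ of the $i$-blocks of $\hat Q$. So there are at most $4(L_i/L_{i+1})^\kappa|\hat Q|^2$ such pairs.
3. For each remaining pair, the event in (3.1) occurs with $Q=Q_i(x)$ and $Q'=Q_i(y)$, and Lemma 3.4 applies with $p=L_{i+1}^{-s'}$.

Hence $(\mathbb E|Y|)^2\le\mathbb E|Y|^2\le b_i|\hat Q|^2$, where

$$b_i=(3L_i/L_{i+1})^d+4(L_i/L_{i+1})^\kappa+4L_{i+1}^{s'}L_i^{2\kappa-2d}.$$

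Note that $\sum_i\sqrt{b_i}<\infty$. Fix a large $i_0$ and apply Lemma 3.3 with $L=L_{i_0}$ and $\delta=L_{i_0}^{-\kappa}$. For all $m\ge i_0$, the expected fraction of sites of $\Lambda$ that have $|\mathscr C_\Lambda(x)|\ge K$ but are not $m$-dense is at most

$$4L_{i_0}^{-\kappa}+\frac{L_{i_0}^{10d}}K+\sum_{i\ge i_0}\sqrt{b_i}.$$

This is less than $\zeta$ if we choose first $i_0$ and then $K$ large. $\square$

*Proof of Corollary 3.2.* By Theorem 3.1, it suffices to show that for fixed $K$,

$$\lim_{r\to\infty}\sup_x\mathbb P\big(x\in\mathscr C_\infty,\ |\mathscr C_{\Lambda_r(x)}(x)|<K\big)=0.$$

Under translation invariance this is monotone convergence. Under (UB), note that the event forces a path of at most $K$ bonds from $x$ to leave $\Lambda_r(x)$. The probability of that is at most its value under $\overline{\mathbb P}$, which does not depend on $x$ and tends to zero. $\square$

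## 4. Proofs of main results.

### 4.1. *Upper bound.*

We assume (LB) throughout this subsection. Our first goal is:

**Proposition 4.1.** *Let $\mathbb P$ be translation invariant. For every $\Delta'>\Delta$,*

$$\lim_{|x|\to\infty}\mathbb P\big(0,x\in\mathscr C_\infty,\ D(0,x)>(\log|x|)^{\Delta'}\big)=0.$$

*If* (1.3) *holds, then also*

$$\lim_{C\to\infty}\limsup_{|x|\to\infty}\mathbb P\big(0,x\in\mathscr C_\infty,\ D(0,x)>C(\log|x|)^{\Delta}\big)=0.$$

We set up the construction in enough generality for its later uses. Given $\eta\in(0,1]$, obtain $\omega^\circ$ from $\omega$ by erasing each bond independently with probability $\eta$. Let $\mathscr G_R$ be the graph formed by $\omega^\circ$ and all occupied bonds of length at most $R$. Let $\mathscr F_R$ be the $\sigma$-algebra generated by $\omega^\circ$ and $\{\omega_e:|e|\le R\}$. The next lemma is a form of sprinkling that needs no independence.

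**Lemma 4.2.** *Let $H$ be a finite set of bonds longer than $R$, each with $\hat p_e\ge p$ almost surely. Then*

$$\mathbb P(\omega_e=0\text{ for all }e\in H\mid\mathscr F_R)\le \exp(-\eta p|H|).$$

*The set $H$ may be chosen $\mathscr F_R$-measurably.*

*Proof.* Condition on $\omega^\circ$ and on all $\omega_f$ with $f\ne e$. If $\omega^\circ_e=1$, then $e$ is occupied. Otherwise it is occupied with probability $\eta\hat p_e/(1-\hat p_e+\eta\hat p_e)\ge\eta p$. Apply this to the bonds of $H$ one at a time. For a random $H$, decompose according to its value. $\square$

Let $\sigma(r)\to s$ be a function such that, for large $r$, we have $\hat p_e\ge|e|^{-\sigma(r)}$ whenever $r\le|e|\le r^2$. Unless stated otherwise, $\sigma(r)=s+\epsilon(r)$. The parameters of the construction are a small $\kappa>0$, positive integers $R_0$ and $n_0$, and $\eta\in[R_0^{-\kappa},1]$. Define

$$\delta_j=4^{-j}R_0^{-\kappa},\qquad n_j=2^j(n_0+1)-1,\qquad R_{j+1}=\Big\lfloor\tfrac17\big(\delta_{j+1}^4R_j^{2d}\big)^{1/\sigma(R_j)}\Big\rfloor.\tag{4.1}$$

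Fix $\lambda\in(1,1/\gamma)$.

**Lemma 4.3.** *There is a constant $C=C(d,s,\lambda)$ with the following property. If $\kappa$ is small enough and $R_0$ is large enough in terms of $\kappa$ and $\sigma$, then for all $j\ge0$,*

$$R_j^\lambda\le R_{j+1}\le R_j^2/7,\qquad(11R_j)^d\le\delta_{j+1}R_{j+1}^d,\tag{4.2}$$

*and*

$$\log R_j\ge e^{-C\kappa}\,\gamma^{-j}\log R_0\prod_{i<j}\frac s{\sigma(R_i)}.\tag{4.3}$$

*Proof.* Let $t_j=\log R_j$ and take $t_0\ge1/\kappa$. Suppose inductively that $t_j\ge\lambda^jt_0$. Then

$$\log(1/\delta_{j+1})\le3\kappa(j+1)\lambda^{-j}t_j,$$

and (4.1) yields

$$t_{j+1}\ge\frac{2d}{\sigma(R_j)}\big(1-C'\kappa(j+1)\lambda^{-j}\big)t_j.$$

For small $\kappa$ and large $R_0$ this is at least $\lambda t_j$, which continues the induction. Multiplying these inequalities gives (4.3). The bound $7R_{j+1}\le R_j^2$ follows from $\sigma(R_j)>d$. The last bound in (4.2) follows from $t_{j+1}-t_j\ge(\lambda-1)t_j$ and the estimate on $\delta_{j+1}$. $\square$

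From now on, whenever the construction is used, $\kappa$ and $R_0$ are as in this lemma. Put $J(r)=\min\{j:R_j\ge r\}$. Since $\gamma^{-\Delta}=2$, (4.3) and (2.2) give, as $r\to\infty$,

$$2^{J(r)}\le(\log r)^{\Delta+o(1)},\qquad\text{and}\quad2^{J(r)}=O\big((\log r)^\Delta\big)\ \text{ under (1.3)}.\tag{4.4}$$

Let $W_j(x)$ be the set of sites of $\Lambda_{R_j}(x)$ that can be reached from $x$ in at most $n_j$ steps in $\mathscr G_{3R_j}$. The paths may leave $\Lambda_{R_j}(x)$. The sets of good sites are

$$S_j=\{x:|W_j(x)|\ge\delta_jR_j^d\},\qquad T_j=\bigcap_{i\ge j}S_i.$$

By (4.2), $T_j\subset\mathscr C_\infty$. Say that $x$ and $y$ are *$j$-linked* if an occupied bond joins $W_j(x)$ to $W_j(y)$. This implies $D(x,y)\le2n_j+1=n_{j+1}$.

**Lemma 4.4.** *If $5R_j<|x-y|\le5R_{j+1}$, then*

$$\mathbb P(x,y\in S_j\text{ and they are not }j\text{-linked})\le e^{-1/\delta_{j+1}}\le\delta_{j+1}.\tag{4.5}$$

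*Every box $\Lambda$ of side at least $R_j$ satisfies*

$$\mathbb E\Big|(\Lambda\cap S_0)\setminus\bigcap_{i\le j}S_i\Big|\le2^{d+1}R_0^{-\kappa/2}|\Lambda|.\tag{4.6}$$

*In particular, if $\mathbb P$ is translation invariant, then $\mathbb P(0\in S_0\setminus T_0)\le2^{d+1}R_0^{-\kappa/2}$.*

*Proof.* The sets $W_j(x)$ and $W_j(y)$ are disjoint and $\mathscr F_{3R_j}$-measurable. The bonds between them have lengths in $(3R_j,7R_{j+1}]$, so they satisfy

$$\hat p_e\ge(7R_{j+1})^{-\sigma(R_j)}\ge\delta_{j+1}^{-4}R_j^{-2d}.$$

If $x,y\in S_j$, there are at least $\delta_j^2R_j^{2d}$ of these bonds. Since $\eta\ge\delta_{j+1}$, Lemma 4.2 gives (4.5).

If in addition $|x-y|\le R_{j+1}$, a linking bond has length at most $3R_{j+1}$. Hence

$$5R_j<|x-y|\le R_{j+1}\ \text{ and }\ x,y\text{ are }j\text{-linked}\quad\Longrightarrow\quad y\in W_{j+1}(x).\tag{4.7}$$

Let $Q$ be a box of side $R_{i+1}$ and put $Y=(Q\cap S_i)\setminus S_{i+1}$. Among the pairs $(x,y)\in Y^2$, at most $\delta_{i+1}|Q|^2$ have $y\in W_{i+1}(x)$, because $x\notin S_{i+1}$. By (4.2), at most $\delta_{i+1}|Q|^2$ have $|x-y|\le5R_i$. By (4.7), the remaining pairs are not $i$-linked. So (4.5) gives

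$$\mathbb E|Y|\le(\mathbb E|Y|^2)^{1/2}\le\sqrt{3\delta_{i+1}}\,|Q|.$$

For each $i<j$, cover $\Lambda$ by at most $2^d|\Lambda|/|Q|$ such boxes. Summing over $i$ proves (4.6). $\square$

*Proof of Proposition 4.1.* Fix a small $\kappa$ and let $\zeta>0$. Take for $R_0$ a side length from Corollary 3.2, so large that $2^{d+1}R_0^{-\kappa/2}\le\zeta$. Set $\eta=1$ and $n_0=R_0^d$. If $x$ lies in a box $\Lambda$ of side $R_0$, then $\mathscr C_\Lambda(x)\subset W_0(x)$. Therefore

$$\mathbb E|(\Lambda\cap\mathscr C_\infty)\setminus S_0|\le\zeta|\Lambda|.\tag{4.8}$$

By translation invariance and Lemma 4.4, $\mathbb P(0\in\mathscr C_\infty\setminus T_0)\le2\zeta$.

For large $x$, choose $j$ with $5R_j<|x|\le5R_{j+1}$. Then $j+1\le J(|x|)$, and (4.5) gives

$$\limsup_{|x|\to\infty}\mathbb P\big(0,x\in\mathscr C_\infty,\ D(0,x)>n_{J(|x|)}\big)\le4\zeta.\tag{4.9}$$

Both claims follow from (4.4), since $\zeta$ is arbitrary. $\square$

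We will also use the construction for sites that are only close to good sites.

**Lemma 4.5.** *Suppose that for every $\zeta>0$ there are $i$ and $M$ such that*

$$\sup_x\mathbb P\big(x\in\mathscr C_\infty,\ A(x;M,M)\cap T_i=\varnothing\big)\le\zeta.\tag{4.10}$$

*Then, uniformly as $|x-y|\to\infty$,*

$$\mathbb P\big(x,y\in\mathscr C_\infty,\ D(x,y)>2^{J(|x-y|)}(n_0+2)\big)\to0.$$

*Proof.* Write $J=J(|x-y|)$. For $z\in\Lambda_M(x)$ and $z'\in\Lambda_M(y)$, choose $j$ with $5R_j<|z-z'|\le5R_{j+1}$. As $|x-y|\to\infty$ we have $j\to\infty$, and eventually $i\le j<J$. By (4.5) and a union bound, with probability tending to one all such pairs in $T_i$ satisfy $D(z,z')\le n_J$. Since $2M+n_J\le2^J(n_0+2)$ for large $J$, the probability in question is at most $2\zeta+o(1)$. $\square$

### 4.2. *Lower bound.*

**Proposition 4.6.** *Assume* (UB)*. For every $\Delta'<\Delta$, uniformly as $|x-y|\to\infty$,*

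$$\mathbb P\big(D(x,y)\le(\log|x-y|)^{\Delta'}\big)\to0.$$

*Under* (1.3)*, the same holds with $c(\log|x-y|)^\Delta$ in place of $(\log|x-y|)^{\Delta'}$, for some $c>0$.*

*Proof.* By domination we may work under $\overline{\mathbb P}$. Let $V(n)=\sum_z\overline{\mathbb P}(D(0,z)\le n)$ and $N=|x-y|$. A path of at most $n$ bonds from $x$ to $y$ contains a bond of length at least $N/n$. Split the path at this bond and apply the BK inequality [2]. For $N/n\ge r_0$ this gives

$$\overline{\mathbb P}(D(x,y)\le n)\le n\,(N/n)^{-d}\,V(n)^2.$$

By Lemma A.1 of the Appendix, $\log V(n)\le n^{1/\Delta+o(1)}$, and $\log V(n)=O(n^{1/\Delta})$ under (1.3). In either case $V(n)^2\le N^{1/2}$ for the relevant $n$, and the claim follows. $\square$

*Proof of Theorem 1.1.* By Propositions 4.1 and 4.6, it remains to check that

$$\liminf_{|x|\to\infty}\mathbb P(0,x\in\mathscr C_\infty)>0.\tag{4.11}$$

Let $a=\mathbb P(\mathscr C_\infty\ne\varnothing)>0$. Choose $M$ so that $\mathscr C_\infty$ meets $\Lambda_M(0)\setminus\Lambda_{r_0}(0)$ with probability at least $3a/4$. With probability at least $a/2$, it meets both this annulus and its translate by $x$. Occupying two bonds of length at most $M$ then puts $0$ and $x$ in $\mathscr C_\infty$. There are boundedly many choices for these bonds, so (2.1) gives (4.11). $\square$

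### 4.3. *The sharp asymptotic.*

Assume the hypotheses of Theorem 1.2 and put $\theta=\mathbb P(0\in\mathscr C_\infty)$. By the ergodic theorem,

$$|\mathscr C_\infty\cap\Lambda_R(0)|/|\Lambda_R(0)|\to\theta\quad\text{in }L^1.\tag{4.12}$$

The infinite component is unique. This is a case of [11], and it also follows from what we have proved. Indeed, for fixed $y$, Proposition 4.1 gives $\mathbb P(0,y,x\in\mathscr C_\infty,\ D(0,y)=\infty)\to0$ as $|x|\to\infty$. Now average over $x$ and use (4.12).

Define

$$m(t,\kappa)=\min\big\{n\ge1:\ \mathbb E|A(0;n,R)|\ge R^{d-\kappa}\text{ for some integer }R\ge e^t\big\}.$$

This is nondecreasing in $t$ and nonincreasing in $\kappa$. By Proposition 4.1 and (4.12), there is a constant $C_0$ such that, for every $\kappa>0$,

$$m(t,\kappa)\le C_0t^\Delta\quad\text{for all large }t.\tag{4.13}$$

Hence

$$\ell(t)=\lim_{\kappa\downarrow0}\ \liminf_{i\to\infty}\ 2^{-i}m(\gamma^{-i}t,\kappa),\qquad t>0,$$

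is finite and nondecreasing, and $\ell(t/\gamma)=2\ell(t)$. We write $\ell(t\pm)$ for its one-sided limits. We will show that $D(0,x)$ is asymptotic to $\ell(\log|x|)$.

**Lemma 4.7.** *For all $t,\zeta>0$,*

$$\lim_{k\to\infty}\ \sup_{|x|\le\exp(\gamma^{-k}t)}\mathbb P\big(0,x\in\mathscr C_\infty,\ D(0,x)>2^k(\ell(t+)+\zeta)\big)=0.$$

*Proof.* Pick $t'>t$ with $\ell(t')<\ell(t+)+\zeta$. By (4.3) and (2.2), we can fix $\kappa$ so small that, for all large $R_0$,

$$\log R_j\ge(t/t')\,\gamma^{-j}\log R_0\quad\text{for all }j.\tag{4.14}$$

By the definition of $\ell$, there are arbitrarily large $i$ for which $n_0=m(\gamma^{-i}t',\kappa/3)$ satisfies $n_0+2\le2^i(\ell(t+)+\zeta)$. Fix such an $i$. Take $R_0\ge\exp(\gamma^{-i}t')$ with $\mathbb E|A(0;n_0,R_0)|\ge R_0^{d-\kappa/3}$, and put $\eta=R_0^{-\kappa}$.

If $i$ is large, then $n_0\eta\le\frac12$. Any given occupied path of at most $n_0$ bonds therefore survives in $\omega^\circ$ with probability at least $\frac12$. So $\mathbb E|W_0(0)|\ge\frac12R_0^{d-\kappa/3}$. As $|W_0(0)|\le(3R_0)^d$, we get

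$$\mathbb P(0\in S_0)\ge3^{-d}\big(\tfrac12R_0^{-\kappa/3}-R_0^{-\kappa}\big)>2^{d+1}R_0^{-\kappa/2}.$$

Lemma 4.4 now gives $\mathbb P(0\in T_0)>0$.

The pair $(\omega,\omega^\circ)$ is ergodic, being a factor of the product of $\mathbb P$ with an i.i.d. field. Thus $T_0$ is almost surely nonempty. By uniqueness, every site of $\mathscr C_\infty$ is connected to $T_0$, so (4.10) holds with this set for large $M$.

If $\log|x|\le\gamma^{-k}t$, then $J(|x|)\le k-i$ by (4.14). Lemma 4.5 therefore gives the claim for large $|x|$. For bounded $|x|$ it follows from uniqueness. $\square$

The next lemma joins translates of two large balls. It will give both the lower bound and the continuity of $\ell$.

**Lemma 4.8.** *Let $\kappa\in(0,1/10)$. The following holds for all large integers $R$. Suppose that $|x|\le R$, that $k,k'\le R^\kappa$ are nonnegative integers, and that*

$$\mathbb P\big(|A(0;k,R)|\,|A(x;k',R)|\ge R^{s-\kappa}\big)\ge R^{-\kappa}.$$

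*Then $m(\log R,9\kappa)\le k+k'+1$.*

*Proof.* Take $\eta=R^{-\kappa}/8$, and let $A^\circ$ denote the sets $A$ computed in $\omega^\circ$. Given $\omega$, each site of either set is lost with probability at most $1/8$. By Markov's inequality, both sets keep at least half of their sites with probability at least $1/2$.

There are $O(\log R)$ dyadic ranges for $|A^\circ(0;k,R)|$. So there are numbers $V,V'$ with $VV'=R^{s-\kappa}/8$ such that the events

$$F_y=\big\{|A^\circ(y;k,R)|\ge V,\ |A^\circ(y+x;k',R)|\ge V'\big\}$$

have probability at least $R^{-2\kappa}$. For a box $Q$ of side $R$, the Cauchy–Schwarz inequality gives

$$\sum_{y,z\in Q}\mathbb P(F_y\cap F_z)\ge R^{2d-4\kappa}.$$

Fix $r_1\ge r_0$ with $\epsilon(r_1)\le\kappa$. On $F_y\cap F_z$, the sets $U=A^\circ(y;k,R)$ and $U'=A^\circ(z+x;k',R)$ satisfy $|U||U'|\ge R^{s-\kappa}/8$. At most $(2r_1+1)^d\sqrt{|U||U'|}$ pairs in $U\times U'$ are within distance $r_1$. Each bond accounts for at most two pairs. Hence at least $R^{s-\kappa}/32$ bonds with lengths in $(r_1,4R]$ join $U$ to $U'$, and each has $\hat p_e\ge(4R)^{-s-\kappa}$.

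By Lemma 4.2, given $\mathscr F_{r_1}$, one of these bonds is occupied with probability at least $1-\exp(-cR^{-3\kappa})\ge R^{-4\kappa}$. Therefore

$$R^d\,\mathbb E|A(0;k+k'+1,2R)|\ge\sum_{y,z\in Q}\mathbb P\big(D(y,z+x)\le k+k'+1\big)\ge R^{2d-8\kappa}.$$

Since $R^{d-8\kappa}\ge(2R)^{d-9\kappa}$ for large $R$, the claim follows. $\square$

**Lemma 4.9.** *For every $\kappa\in(0,1/10)$,*

$$\lim_{|x|\to\infty}\mathbb P\big(D(0,x)<m(\log|x|,9\kappa)\big)=0.$$

*Proof.* Put $n=m(\log|x|,9\kappa)-1$. By (4.13), $n\le C_0(\log|x|)^\Delta$. Let $R$ range over the numbers $2^i|x|$ with $i\ge1$, and let $k,k'\ge0$ with $k+k'=n-1$. Consider the decreasing event

$$G_{R,k}=\big\{|A(0;k,R)|\,|A(x;k',R)|<R^{s-\kappa}\big\}.$$

Since $m(\log R,9\kappa)>n$, Lemma 4.8 shows that $\mathbb P(G_{R,k}^c)<R^{-\kappa}$. Define

$$F_{R,k}(u,v)=G_{R,k}\cap\{u\in A(0;k,R),\ v\in A(x;k',R)\}.$$

Then $\sum_{u,v}\mathbb P(F_{R,k}(u,v))\le R^{s-\kappa}$.

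Suppose that $D(0,x)\le n$ and that all the events $G_{R,k}$ occur. Let $e=\{u,v\}$ be a longest bond on a shortest path from $0$ to $x$, with $u$ reached first, after $k$ steps. As $n|e|\ge|x|$, one of our values of $R$ satisfies $R/2\le n|e|<R$. Then $|u|\le R$ and $|v-x|\le R$. So the configuration $\omega\setminus e$, in which $e$ is made vacant, lies in $F_{R,k}(u,v)$.

For large $|x|$, every bond with $|e|\ge R/(2n)$ has $\bar p_e\le R^{-s+\kappa/2}\le\frac12$. For any event $F$, (UB) then gives

$$\mathbb P(\omega_e=1,\ \omega\setminus e\in F)\le\frac{\bar p_e}{1-\bar p_e}\,\mathbb P(\omega_e=0,\ \omega\in F)\le2R^{-s+\kappa/2}\,\mathbb P(F).$$

Summing over $u$, $v$, $k$ and $R$, we obtain

$$\mathbb P(D(0,x)\le n)\le n\sum_R\big(R^{-\kappa}+2R^{-\kappa/2}\big),$$

which tends to zero. $\square$

As in [7], continuity comes from joining two balls of unequal sizes.

**Lemma 4.10.** *The function $\ell$ is continuous on $(0,\infty)$.*

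*Proof.* Let $0<t_1<t_2\le t$, where $t=(t_1+t_2)/(2\gamma)$, and let $\zeta>0$. For $a=1,2$, put

$$N_a=\lfloor\exp(\gamma^{-i}t_a)\rfloor,\qquad k_a=\lfloor2^i(\ell(t_a+)+\zeta)\rfloor.$$

By Lemma 4.7, Markov's inequality and (4.12), with probability at least $\theta-o(1)$ as $i\to\infty$,

$$|A(0;k_a,N_a)|\ge\tfrac12\theta N_a^d\quad\text{for both }a=1,2.$$

Let $R=\lceil\exp(\gamma^{-i}t)\rceil$. Then $R\ge N_a$, and $(N_1N_2)^d\sim R^s$ because $st=d(t_1+t_2)$. Lemma 4.8 with $x=0$ gives $m(\gamma^{-i}t,9\kappa)\le k_1+k_2+1$ for each small $\kappa$ and all large $i$. It follows that

$$2\ell\Big(\frac{t_1+t_2}2\Big)=\ell(t)\le\ell(t_1+)+\ell(t_2+).$$

Given $u>0$, apply this with $t_1=u-h$ and $t_2=u+2h$, and let $h\downarrow0$. The result is $2\ell(u+)\le\ell(u-)+\ell(u+)$. As $\ell$ is nondecreasing, it is continuous at $u$. $\square$

*Proof of Theorem 1.2.* Write $\log|x|=\gamma^{-k}t$ with $k$ an integer and $t\in[1,1/\gamma)$. By compactness, it suffices to consider sequences $|x|\to\infty$ along which $t$ converges to some $t_*$. Let $0<t_-<t_*<t_+$ and $\zeta>0$.

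Apply Lemma 4.7, Lemma 4.9 with $\kappa$ small, and (4.11). Conditionally on $0,x\in\mathscr C_\infty$, with probability tending to one,

$$\ell(t_-)-\zeta\le2^{-k}D(0,x)\le\ell(t_+)+\zeta.$$

By Lemma 4.10, $2^{-k}D(0,x)\to\ell(t_*)$ in conditional probability. Proposition 4.6 shows that $\ell(t_*)>0$, and every $t_*\in[1,1/\gamma]$ arises in this way. Since $2^{-k}\ell(\log|x|)=\ell(t)\to\ell(t_*)$, we obtain (1.4) with

$$\phi(r)=\ell(\log r)/(\log r)^\Delta.$$

The identity $\phi(r^\gamma)=\phi(r)$ follows from $\ell(\gamma t)=\ell(t)/2$ and $\gamma^\Delta=1/2$. $\square$

### 4.4. *Models without translation invariance.*

*Proof of Theorem 1.4.* In both parts the lower bound on $D$ is Proposition 4.6, so we only prove the upper bound.

(a) Let $\zeta'>0$, and choose the parameters as in the proof of Proposition 4.1 with $\zeta'$ in place of $\zeta$. Corollary 3.2 applies under (UB), so (4.8) holds for every box of side $R_0$. Let $S^*$ be the intersection of the sets $S_j$ with $R_j\le N$. By (4.6) and a covering of $\Lambda$ by boxes of side $R_0$,

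$$\mathbb E|(\Lambda\cap\mathscr C_\infty)\setminus S^*|\le(2^d+1)\zeta'|\Lambda|.$$

By (4.5), $\mathbb P(x,y\in S^*,\ D(x,y)>n_{J(|x-y|)})\to0$ uniformly over $x,y\in\Lambda$ with $|x-y|\ge\sqrt N$. The other pairs form a vanishing fraction. Now use (4.4) and let $\zeta'\downarrow0$.

(b) Let $p_e=\mathbb P(\omega_e=1)$ and $\theta=\inf_x\mathbb P(x\in\mathscr C_\infty)$. Fix a small $\kappa$. By Corollary 3.2, there is an arbitrarily large $R_0$ such that every box $\Lambda$ of side $R_0$ satisfies

$$\mathbb E\big|\{x\in\Lambda:|\mathscr C_\Lambda(x)|\ge R_0^{d-\kappa}\}\big|\ge\tfrac34\theta|\Lambda|.$$

Put $a=\theta R_0^{-2d}/4$. Write $\omega$ as the union of two independent configurations $\omega'$ and $\omega''$ of independent bonds, with $\mathbb P(\omega''_e=1)=ap_e$. Then $\mathbb P(\omega'_e=1)\ge p_e/2$.

Run the construction of Section 4.1 for $\omega'$, with $\sigma(r)=s+\epsilon(r)+1/\log r$, $\eta=1$ and $n_0=R_0^d$. Since $\omega'\le\omega$, the proof of Lemma 4.5 remains valid when the sets $T_j$ refer to $\omega'$ while $A$, $D$ and $\mathscr C_\infty$ refer to $\omega$. By (4.4), it thus suffices to verify (4.10).

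We first show that good sites are found everywhere. In a box $\Lambda$ of side $R_0$, the configurations $\omega$ and $\omega'$ agree except with probability at most $\theta/4$. Hence $\mathbb E|\Lambda\cap S_0|\ge\theta|\Lambda|/2$. Put $\rho=2^{-d-3}\theta$. If $R_0$ is large, (4.6) shows that $\mathbb E|Q\cap S_j|\ge2\rho|Q|$ for every box $Q$ of side $R_{j+1}$.

Call a probability *negligible* if it decays faster than every power of $R_j$ as $j\to\infty$, uniformly in position. The event $\{x\in S_j\}$ depends only on bonds within distance $3n_jR_j$ of $x$, and $n_j=R_j^{o(1)}$. Split $Q$ into residue classes modulo $7n_jR_j$. Within each class these events are independent, and by (4.2) each class has at least $R_j^c$ sites for some $c>0$ and all large $j$. By Hoeffding's inequality, $\mathbb P(|Q\cap S_j|<\rho|Q|)$ is negligible.

The bound $e^{-1/\delta_{j+1}}$ in (4.5) is negligible too, because $1/\delta_{j+1}\ge4^j$ and $\log R_j\le2^j\log R_0$. Suppose that $x\in Q\cap S_j$, that $|Q\cap S_j|\ge\rho|Q|$, and that $x$ is $j$-linked to all $y\in Q\cap S_j$ with $|x-y|>5R_j$. Then (4.7) and (4.2) give $|W_{j+1}(x)|\ge(\rho-\delta_{j+1})|Q|$, so $x\in S_{j+1}$ for large $j$. It follows in turn that

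$$\mathbb P(x\in S_j\setminus S_{j+1}),\qquad\mathbb P(x\in S_j\setminus T_j),\qquad\mathbb P(|Q\cap T_j|<\rho|Q|)$$

are negligible.

It remains to attach a given site $x$ to $T_j$. Let $K=R_{j+1}^{3d}$ and $r=K^{4/(s-d)}$. With probability tending to one as $j\to\infty$, every $u\in\Lambda_{Kr}(x)$ has a site $z(u)\in T_j$ with $r_0\le|u-z(u)|\le R_{j+1}$. We choose $z(u)$ as a function of $\omega'$.

Explore the component of $x$ in $\omega$ one site at a time, starting from $x_1=x$ and examining all bonds at $x_k$ in step $k$. If $x\in\mathscr C_\infty$, the exploration lasts at least $K$ steps. By (UB), the probability that these steps reveal an occupied bond longer than $r$ is $O(Kr^{-(s-d)/2})=O(1/K)$. Otherwise $x_1,\dots,x_K\in\Lambda_{Kr}(x)$.

Now condition on $\omega'$. As long as no explored site belongs to $T_j$, the bond $\{x_k,z(x_k)\}$ has not been examined before step $k$. It is then occupied in $\omega''$ with conditional probability at least $aR_{j+1}^{-2d}$. The probability that all $K$ attempts are made and fail is at most $\exp(-aR_{j+1}^d)$.

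All these bounds are uniform in $x$. So (4.10) holds with $i=j$ large and $M=\lceil Kr\rceil+R_{j+1}$. $\square$

### 4.5. *Necessity of the integral condition.*

*Proof of Theorem 1.3.* Bonds of length one will always be occupied. For longer bonds put

$$p_e^{(0)}=|e|^{-s},\qquad p_e^{(1)}=\min\{1,|e|^{-s+\epsilon(|e|)}\}.$$

For $a\ge2$, consider two independent models.

- In the *slow* model, bonds shorter than $a$ are occupied and the others have probability $p^{(0)}_e$.
- In the *fast* model, bonds shorter than $a$ have probability $p_e^{(0)}$ and the others have probability $p_e^{(1)}$.

In the slow model, Proposition 4.6 gives $D(0,x)\ge c(a)(\log|x|)^\Delta$ with probability tending to one. In the fast model we may take $\sigma(r)=s-\epsilon(r^2)$. Since $R_i^2\le R_0^{2^{i+1}}$ and (2.2) fails, the product in (4.3) diverges. Hence $2^{J(r)}=o((\log r)^\Delta)$, and (4.9) shows that $D(0,x)/(\log|x|)^\Delta\to0$ in probability.

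Set $a_1=2$. Given $a_i$, choose $x_i$ with $|x_i|\ge a_i$ and $m_i>0$ so that, for $a=a_i$,

$$\mathbb P^{\rm fast}(D(0,x_i)\le m_i)\ge1-1/i,\qquad\mathbb P^{\rm slow}(D(0,x_i)>im_i)\ge1-1/i.$$

Next choose an integer $b_i\ge|x_i|$ so that, for independent bonds with probabilities $p^{(1)}_e$, all paths of at most $im_i$ bonds from the origin stay in $\Lambda_{b_i}(0)$ with probability at least $1-1/i$. Put $a_{i+1}=2b_i+1$.

For each $i$, independently, attach a uniform label and a fair $\{0,1\}$-valued coin to every site. Let $\xi_i(z)$ be the coin at the site with the smallest label in $\Lambda_{w_i}(z)$. Take $w_i$ so large that $\xi_i\equiv0$ on $\Lambda_{b_i}(0)$ with probability at least $1/3$, and likewise for $\xi_i\equiv1$.

Given these fields, let the bonds be independent, and let $e=\{u,v\}$ with $a_i\le|e|<a_{i+1}$ be occupied with probability $p_e^{(\xi_i(u)\xi_i(v))}$. The resulting law is a factor of an i.i.d. field, so it is mixing. It satisfies $p_e^{(0)}\le\hat p_e\le p_e^{(1)}$, and hence (LB) and (UB).

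All bonds in $\Lambda_{b_i}(0)$ are shorter than $a_{i+1}$. If $\xi_i\equiv1$ there, the configuration in this box dominates the fast model. By the choice of $b_i$, we then have $D(0,x_i)\le m_i$ with conditional probability at least $1-2/i$.

If $\xi_i\equiv0$ there, the configuration in the box is dominated by the slow model, and the whole configuration is dominated by the model with probabilities $p^{(1)}_e$. Then $D(0,x_i)>im_i$ with conditional probability at least $1-2/i$. $\square$

## APPENDIX

We prove the volume bound used in Proposition 4.6. The method is that of Trapman [16] and Biskup [5], adapted to keep track of $\epsilon$. Recall that $V(n)=\sum_z\overline{\mathbb P}(D(0,z)\le n)$, which is finite.

**Lemma A.1.** *We have $\log V(n)\le n^{1/\Delta+o(1)}$. Under* (1.3)*, $\log V(n)=O(n^{1/\Delta})$.*

*Proof.* Let $R\ge r_0$. A path of at most $n$ bonds from the origin either stays in $\Lambda_{nR}(0)$ or contains a bond longer than $R$. By the BK inequality,

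$$V(n)\le(3nR)^d+CR^{d-s+\epsilon(R)}\sum_{k+k'=n-1}V(k)V(k').\tag{A.1}$$

Put $\vartheta=1/\Delta\in(0,1)$, so that $2^{1-\vartheta}=s/d$. Let $M(t)$ be the least number $M\ge1$ such that $\log V(k)\le Mk^\vartheta$ for all $k\le t$.

For $k+k'\le n$, concavity gives $k^\vartheta+(k')^\vartheta\le(s/d)n^\vartheta$. If $\max\{k,k'\}>3n/4$, this improves by a factor $b<1$ that depends only on $\vartheta$. Set

$$u=\max\{M(3n/4),\,bM(n-1)\},\qquad R=\exp(un^\vartheta/d).$$

Every product in (A.1) is then at most $R^s$, so $V(n)\le C'n^dR^{d+\epsilon(R)}$. For large $n$ this gives

$$\log V(n)\le(1+\alpha_n)\,un^\vartheta,\qquad\text{where }\ \alpha_t=\epsilon\big(e^{t^\vartheta/d}\big)+t^{-\vartheta/2}.$$

Once $(1+\alpha_n)b\le1$, it follows that

$$M(n)\le\max\{M(n-1),\,(1+\alpha_n)M(3n/4)\}.$$

Since $\alpha_t$ is nonincreasing, we get $M(4t/3)\le(1+\alpha_t)M(t)$ for all large $t$. As $\alpha_t\to0$, this implies $M(t)=t^{o(1)}$. Under (1.3), the numbers $\alpha_t$ are summable along $t=(4/3)^i$ by (2.2), so $M$ is bounded. $\square$
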